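# Restricted spinors and two stability problems: associative cones and minimal Lagrangian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every associative cone in $\mathbb R^7$ with smooth link, other than a plane, has stability index at least $1$. This bound is sharp. It follows that a generic co-closed $G_2$-structure has no conically singular associative submanifolds. We also prove that the Clifford torus is the only closed orientable Hamiltonian stable minimal Lagrangian surface in $\mathbb{CP}^2$, and we give the corresponding classification in $S^2\times S^2$. These classifications were known in genus at most $4$ and at most $2$, respectively. Both proofs use restrictions of ambient spinors as test sections, following an idea of Ginoux.

## 1. Introduction

### 1.1 Associative cones

The proposals of Joyce [J] and Doan–Walpuski [DW] for counting associative submanifolds require knowing which singularities occur for generic $G_2$-structures. Bera [Be] reduced this question, for conical singularities, to a spectral problem.

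Let $C\subset\mathbb R^7$ be an associative cone whose link $\Sigma\subset S^6$ is a smooth closed surface. The Fueter operator $\sum e_a\times\nabla^\perp_{e_a}$ on normal fields of $C$ is the linearization of the associative equation [Mc]. Let $d_\lambda$ be the dimension of the space of fields in its kernel that are homogeneous of degree $\lambda$. The *lower stability index* is
$$\operatorname{s-ind}_-(C)=\frac{d_{-1}}2+\sum_{-1<\lambda<1}d_\lambda-7 .$$
The *stability index* $\operatorname{s-ind}(C)$ is obtained by adding $d_1$ and subtracting the dimension of the stratum containing $\Sigma$ in the moduli space of links. It satisfies $\operatorname{s-ind}(C)\ge\operatorname{s-ind}_-(C)$ [Be, §1].

Bera asks which conically singular associatives occur in generic $0$- and $1$-parameter families, and which cones have stability index $0$ or $1$ [Be, Questions 1.1, 1.2]. He excludes index $0$ in three cases [Be, Theorem 1.10]:

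- links of genus one;
- null-torsion links, using work of Madnick;
- special Lagrangian cones, using work of Haskins.

We exclude it in general.

**Theorem A.** *Every associative cone $C\subset\mathbb R^7$ with smooth closed link, other than a 3-plane, satisfies*
$$\operatorname{s-ind}(C)\ge\operatorname{s-ind}_-(C)\ge1 .$$

Equality holds for the Harvey–Lawson $T^2$-cone [Be, Theorem 1.10]. Below, "conically singular" is meant as in [Be], with a nonempty finite set of singular points modelled on cones as in Theorem A.

**Corollary B.** *For a comeager set of co-closed $G_2$-structures on a 7-manifold, there are no conically singular associative submanifolds. Along a comeager set of paths of such structures, every conically singular associative has exactly one singular point, and its cone has stability index $1$.*

This settles the $0$-parameter case of Bera's first question and the index $0$ case of the second. We do not classify the cones of index $1$.

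### 1.2 Minimal Lagrangian surfaces

Let $\Sigma$ be a closed connected minimal Lagrangian submanifold of a Kähler–Einstein manifold with $\mathrm{Ric}=\kappa g$. Oh [O] proved that $\Sigma$ is Hamiltonian stable if and only if its first positive Laplace eigenvalue satisfies $\lambda_1\ge\kappa$.

Urbano proved that the Clifford torus is the only Hamiltonian stable minimal Lagrangian torus in $\mathbb{CP}^2$ [U1]. He later proved that it is the only orientable example of genus at most $4$ [U2]. Castro and Urbano [CU] classified the orientable examples in $S^2\times S^2$ of genus at most $2$. We remove both genus restrictions.

**Theorem C.** *Let $\Sigma$ be a closed connected orientable surface, and let $\Sigma\to M$ be a Hamiltonian stable minimal Lagrangian immersion.*

1. *If $M=\mathbb{CP}^2$, it is congruent to the embedding of the Clifford torus $\{|z_0|=|z_1|=|z_2|\}$.*
2. *If $M=S^2\times S^2$, it is congruent to the embedding of the antidiagonal $\{(x,-x)\}$ or of the product of two equators.*

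These three surfaces are Hamiltonian stable. The non-orientable case is not treated here.

### 1.3 Method

Ginoux [G], building on Bär [Bä], identifies the restriction of the ambient spinor bundle with natural bundles on a submanifold. On a Lagrangian these are the bundles of differential forms. For a minimal submanifold, the twisted Dirac operator equals the Dirac–Witten operator, which is built from the ambient connection. Special ambient spinors therefore restrict to test sections whose Rayleigh quotients do not involve the second fundamental form.

For Theorem A we apply this idea to spinors on $\mathbb R^7$ with linear coefficients. They give an exact sum rule (Lemma 2). The main new step is an uncertainty inequality (Lemma 3), which shows that the eigensections coming from translations cannot account for the sum.

For Theorem C we use Ginoux's identification in degree one. Under it, the conjugate Hodge star is parallel for the ambient connection and turns holomorphic vector fields into test functions.

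Averaging over ambient vector fields goes back to Simons [S] and Lawson–Simons [LS]. Test fields of the form $fv^\perp$, and fields rotated by a parallel complex structure, are also used for the Morse index in [BK].

Throughout, $\Delta\ge0$ is the Laplacian of $\Sigma$, acting componentwise on vector-valued functions. The area measure is normalized to have mass $1$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the real $L^2$ product and norm.

## 2. The Dirac operator of an associative cone

Identify $\mathbb R^7$ with the imaginary octonions. Left multiplication makes $\mathbb O$ the spinor module of $\mathbb R^7$. The operators $v\cdot$ are skew and satisfy
$$v\cdot w\cdot s+w\cdot v\cdot s=-2\langle v,w\rangle s .$$
Strings of products always denote compositions of left multiplications.

Let $x$ be the position vector of $\Sigma$ and $e_1,e_2$ a local orthonormal tangent frame. The cone is associative precisely when
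$$\mathbb H_x=\operatorname{span}(1,x,e_1,e_2)$$
is a quaternion subalgebra at each point. Then $\Sigma$ is oriented by the condition $x\cdot e_1=e_2$. It is minimal because $C$ is calibrated [HL], so $\Delta x=2x$.

The rank four bundle $N=\mathbb H_x^\perp$ is the normal bundle of $\Sigma$ in $S^6$. The Cayley–Dickson construction gives $\mathbb H_x\cdot N\subset N$ and $N\cdot N\subset\mathbb H_x$. Let $\nu:\mathbb O\to N$ be the orthogonal projection, and let $B$ be the second fundamental form of $\Sigma$ in $S^6$.

For $F:\Sigma\to\mathbb O$ define
$$JF=x\cdot F,\qquad DF=F+\sum_{a=1}^2x\cdot e_a\cdot\partial_{e_a}F .$$
The operator $J$ is orthogonal, preserves $N$, and satisfies $J^2=-1$.

**Lemma 1.**

(a) *$D$ commutes with $\nu$.*

(b) *$J^{-1}\Delta J=\Delta+2D$. In particular, $D$ is symmetric and $DJ=-JD$.*

(c) *$|(D-1)F|^2\le2|dF|^2$ pointwise.*

*Proof.* (a) The operator $\xi=x\cdot e_1\cdot e_2\cdot$ is a symmetric involution equal to $-1$ on $\mathbb H_x$. It anticommutes with multiplication by a unit normal vector, so its trace is zero. Hence $\xi=1$ on $N$, and $\nu=(1+\xi)/2$.

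Since $\xi$ commutes with $x\cdot$ and $e_a\cdot$, it suffices to show that $\sum_a e_a\cdot\partial_{e_a}\xi=0$. Take a frame that is parallel at the point considered. There $\partial_{e_a}x=e_a$ and $\partial_{e_a}e_b=B_{ab}-\delta_{ab}x$. As operators,
$$\partial_{e_a}\xi=x\cdot(B_{a1}\cdot e_2+e_1\cdot B_{a2}).$$
The Clifford relations and $B_{12}=B_{21}$ give
$$\sum_ae_a\cdot\partial_{e_a}\xi=x\cdot(B_{11}+B_{22})\cdot e_1\cdot e_2=0 .$$

(b) By the product rule,
$$\Delta(x\cdot F)=2x\cdot F+x\cdot\Delta F-2\sum_ae_a\cdot\partial_{e_a}F=x\cdot(\Delta F+2DF).$$
Thus $2D=J^{-1}\Delta J-\Delta$. This operator is symmetric and changes sign under conjugation by $J$.

(c) This is the Cauchy–Schwarz inequality. ∎

By (a), a section $W$ of $N$ satisfies $DW=W+\sum_a x\cdot e_a\cdot\nabla_{e_a}^\perp W$. So $D$ restricts to a self-adjoint elliptic operator $D_N$ on $N$.

Let $r$ be the radial coordinate on $C$. The Fueter operator sends $r^\lambda W$ to
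$$r^{\lambda-1}\Big(\lambda\,x\cdot W+\sum_ae_a\cdot\nabla^\perp_{e_a}W\Big)=r^{\lambda-1}J(\lambda+1-D)W .$$
Therefore
$$d_\lambda=\dim\ker(D_N-\lambda-1).\tag{1}$$
Constant spinors $s\in\mathbb O$ satisfy $Ds=s$, so (a) also gives
$$D_N(\nu s)=\nu s.\tag{2}$$

## 3. Proof of Theorem A

Let $m$ be the dimension of the linear span of $\Sigma$. Let $E$ be the space of restrictions to $\Sigma$ of linear maps $\mathbb R^7\to\mathbb O$, and let $P$ be the $L^2$-orthogonal projection onto $E$. Every $F\in E$ satisfies $\Delta F=2F$, and so has mean zero. Fix an orthonormal basis $s_1,\dots,s_8$ of $\mathbb O$.

**Lemma 2 (sum rule).** *If $(\psi_b)$ is an orthonormal eigenbasis of $D_N$ with eigenvalues $\mu_b$, then*
$$\sum_b(4-\mu_b^2)\,\|P\psi_b\|^2=4m .$$

*Proof.* Let $f_1,\dots,f_m$ be an $L^2$-orthonormal basis of the linear functions on $\Sigma$, and put $\Psi_{j\ell}=f_j\,\nu s_\ell$. By (2),
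$$D\Psi_{j\ell}=f_j\,\nu s_\ell+x\cdot\nabla f_j\cdot\nu s_\ell .$$
The two terms are pointwise orthogonal, because $x\cdot\nabla f_j\cdot$ is skew. We have $\sum_\ell|\nu s_\ell|^2=4$ and $\|\nabla f_j\|^2=2$. Hence
$$\sum_{j,\ell}\|\Psi_{j\ell}\|^2=4m,\qquad\sum_{j,\ell}\|D\Psi_{j\ell}\|^2=12m .$$

The functions $f_js_\ell$ form an orthonormal basis of $E$. Since $\psi_b$ is normal,
$$\sum_{j,\ell}(\Psi_{j\ell},\psi_b)^2=\sum_{j,\ell}(f_js_\ell,\psi_b)^2=\|P\psi_b\|^2.$$
Parseval's identity now gives $\sum_b\|P\psi_b\|^2=4m$ and $\sum_b\mu_b^2\|P\psi_b\|^2=12m$. ∎

The next lemma says that if $Du=u$, then $u$ and $Ju$ cannot both be close to linear.

**Lemma 3 (uncertainty inequality).** *If $u:\Sigma\to\mathbb O$ satisfies $Du=u$, then*
$$\|Pu\|^2+\|PJu\|^2\le\tfrac32\|u\|^2 .$$

*Proof.* Let $F\in E$ and $G\in JE$. Then $\Delta F=2F$ and $J^{-1}\Delta JG=2G$, so Lemma 1(b) gives
$$(F,DG)=0.\tag{3}$$
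Write $G=JF'$ with $F'\in E$. By Lemma 1(b) and (c),
$$\|(D+1)G\|^2=\|(D-1)F'\|^2\le2\|dF'\|^2=4\|G\|^2.\tag{4}$$

Assume $\|u\|=1$. Take $F=Pu$ and $G=J^{-1}PJu$, the orthogonal projections of $u$ onto $E$ and $JE$. Set $\alpha=\|F\|^2$ and $\beta=\|G\|^2$. Then
$$F=\alpha u+F_0,\qquad G=\beta u+G_0,$$
where $F_0$ and $G_0$ are orthogonal to $u$, and
$$\|F_0\|^2=\alpha(1-\alpha),\qquad\|G_0\|^2=\beta(1-\beta).$$

Since $D$ is symmetric, $DG_0$ is also orthogonal to $u$. So (4) reads
$$4\beta^2+\|(D+1)G_0\|^2\le4\beta .$$
This says $\|(D+1)G_0\|\le2\|G_0\|$, and hence $\|DG_0\|\le3\|G_0\|$. By (3),
$$\alpha\beta=-(F_0,DG_0)\le3\sqrt{\alpha(1-\alpha)\beta(1-\beta)} .$$

Put $t=\alpha+\beta\le2$. If $\alpha\beta=0$, then $t\le1$. Otherwise $\alpha\beta\le9(1-\alpha)(1-\beta)$, so
$$0\le9-9t+8\alpha\beta\le9-9t+2t^2=(3-2t)(3-t).$$
In both cases $t\le3/2$. ∎

**Lemma 4.** *If $\psi_1,\dots,\psi_{d_0}$ is an orthonormal basis of $\ker(D_N-1)$, then*
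$$\sum_k\big(\|P\psi_k\|^2+\|PJ\psi_k\|^2\big)\le\tfrac32d_0-2 .$$

*Proof.* Let $c_k\in\mathbb O$ be the mean of $\psi_k$, and put $u_k=\psi_k-c_k$. The function $u_k$ need not be normal, but it satisfies $Du_k=u_k$ and $\|u_k\|^2=1-|c_k|^2$.

We have $Pc_k=0$ and $Jc_k\in E$. Moreover $(Jc_k,PJu_k)=(c_k,u_k)=0$. By Lemma 3,
$$\|P\psi_k\|^2+\|PJ\psi_k\|^2=|c_k|^2+\|Pu_k\|^2+\|PJu_k\|^2\le\tfrac32-\tfrac12|c_k|^2 .$$
By (2), each $\nu s_\ell$ lies in the span of the $\psi_k$. Therefore
$$\sum_k|c_k|^2=\sum_{k,\ell}(\psi_k,\nu s_\ell)^2=\sum_\ell\|\nu s_\ell\|^2=4 .$$
Summing the previous inequality over $k$ proves the lemma. ∎

**Proof of Theorem A.** By (2), each component of $\Sigma$ contributes at least $4$ to $d_0$. If $\Sigma$ is disconnected, then $d_0\ge8$ and the theorem follows. Assume that $\Sigma$ is connected.

We first check that $d_0\ge7$. Suppose that $\nu v\equiv0$ for a unit vector $v\in\mathbb R^7$. Write $v=fx+X$ with $X$ tangent to $\Sigma$. Differentiating and taking normal parts gives $B(X,\cdot)=0$. As $B$ is trace-free, it vanishes wherever $X\neq0$, that is, wherever $x\ne\pm v$. Then $C$ is a plane, which is excluded. So $v\mapsto\nu v$ is injective on $\mathbb R^7$, and $d_0\ge7$.

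The number $d_{-1}$ is even, since $J$ preserves $\ker D_N$. Thus $\operatorname{s-ind}_-(C)$ is a nonnegative integer. Suppose that it is zero. By (1) and $DJ=-JD$, the only eigenvalues of $D_N$ in $(-2,2)$ are then $1$ and $-1$. Each has multiplicity $7$, and $J$ exchanges their eigenspaces.

*Case $m=7$.* In Lemma 2, the terms with $|\mu_b|\ge2$ are nonpositive. Dropping them and using Lemma 4 gives
$$28\le3\sum_{k=1}^7\big(\|P\psi_k\|^2+\|PJ\psi_k\|^2\big)\le3\Big(\frac{21}2-2\Big)=\frac{51}2,$$
a contradiction.

*Case $m\le6$.* This case is in [Be, Theorem 1.10(iv)], and we include the argument. Choose a unit vector $v\in\mathbb R^7$ orthogonal to the span of $\Sigma$. It is a constant section of $N$, and $C$ is special Lagrangian in $v^\perp\cong\mathbb C^3$. A special Lagrangian cone in $\mathbb C^3$ whose link is a sphere is a plane [H, Theorem B]. So $\Sigma$ has positive genus, and carries a nonzero vector field $X$ dual to a harmonic 1-form.

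Put $W=X\cdot v$, a nonzero section of $N$. Then
$$DW=W+\sum_ax\cdot e_a\cdot\big(\nabla_{e_a}X+B(e_a,X)-\langle e_a,X\rangle x\big)\cdot v .$$
Harmonicity gives $\sum_ae_a\cdot\nabla_{e_a}X=0$ in the Clifford algebra. The last term in the bracket contributes $-x\cdot X\cdot x\cdot v=-W$. The term containing $B$ lies in $\mathbb H_x$, and so vanishes by Lemma 1(a). Hence $D_NW=0$, again a contradiction. ∎

**Proof of Corollary B.** Bera [Be, Theorem 1.17] proves the following about associatives with singularities modelled on cones $C_1,\dots,C_k$. For a comeager set of co-closed $G_2$-structures, there are none with $\sum\operatorname{s-ind}(C_i)>0$. Along a comeager set of paths, there are none with $\sum\operatorname{s-ind}(C_i)>1$. By Theorem A this sum is at least $k$. ∎

## 4. Proof of Theorem C

The notation of this section is independent of Sections 2 and 3. We write $i$ for the complex structure of $M$ and $\nabla$ for its Levi-Civita connection. An oriented orthonormal frame $e_1,e_2$ of $\Sigma$ is a unitary frame of $TM|_\Sigma$, because $\Sigma$ is Lagrangian.

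### 4.1 The standard embeddings

We embed $M$ isometrically in $\mathbb R^n$, with position vector $y$ and second fundamental form $\sigma$.

For $\mathbb{CP}^2$ we take $\kappa=6$ and $n=8$. Here $\mathbb R^8$ is the space of trace-free Hermitian $3\times3$ matrices, with inner product $\frac12\operatorname{tr}(ab)$. For $|z|=1$ and $u,v\in z^\perp$,
$$y=zz^*-\tfrac13,\qquad\sigma(u,v)=uv^*+vu^*-2\langle u,v\rangle zz^* .$$

For the product of unit spheres we take $\kappa=1$ and $n=6$, with
$$y=(y_1,y_2),\qquad\sigma(u,v)=-\big(\langle u_1,v_1\rangle y_1,\ \langle u_2,v_2\rangle y_2\big).$$

In both cases $\sigma$ is parallel, its values span the normal space, and $\sigma(iu,iv)=\sigma(u,v)$. Also $\sum_k\sigma(e_k,e_k)=-\kappa y$, so minimality gives $\Delta y=\kappa y$ on $\Sigma$.

For $a\in\mathbb R^n$, let $a^\top$ be its projection to $TM$ and put $H_a=\nabla a^\top$. Then $\langle H_au,v\rangle=\langle a,\sigma(u,v)\rangle$. Thus $H_a$ is complex linear and Hermitian, with complex trace $-\kappa\langle a,y\rangle$. We will use the following fact:
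$$\text{if }a^\top=0\text{ on a nonempty open subset of }\Sigma,\text{ then }a=0.\tag{5}$$
Indeed, on that subset $H_a$ vanishes on $T\Sigma$, and hence on $TM$. So $a$ is orthogonal to both the tangent and the normal space of $M$.

### 4.2 A parallel symmetry

On $TM|_\Sigma=T\Sigma\otimes\mathbb C$ define the conjugate Hodge star
$$\jmath(z_1e_1+z_2e_2)=-\bar z_2e_1+\bar z_1e_2 .$$
It is a globally defined antilinear isometry, since $\Sigma$ is oriented.

Let $B$ be the second fundamental form of $\Sigma$ in $M$. The cubic form $\langle B(\cdot,\cdot),i\,\cdot\rangle$ is totally symmetric, and it is trace-free by minimality. So the connection matrix of $\nabla$ in the frame $e_1,e_2$ takes values in $\mathfrak{su}(2)$. Such matrices commute with $\jmath$. Hence $\nabla\jmath=0$.

Define a symmetric endomorphism $T$ of $TM|_\Sigma$ by
$$\sum_k|\sigma(e_k,V)|^2=\tfrac\kappa2|V|^2+\langle TV,V\rangle .$$
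For $\mathbb{CP}^2$ and $V=z_1e_1+z_2e_2$, the formula for $\sigma$ gives
$$\langle TV,V\rangle=2\operatorname{Re}(z_1^2+z_2^2).\tag{6}$$

For $S^2\times S^2$, choose a unit vector $u_1$ tangent to the first factor. Then $u_2=\jmath u_1$ is tangent to the second factor. Write
$$e_1=pu_1+qu_2,\qquad e_2=\jmath e_1=-\bar qu_1+\bar pu_2 .$$
The projections of $\Sigma$ to the two factors have Jacobians $c$ and $-c$, where $c=\operatorname{Im}(pq)$. For $V=w_1u_1+w_2u_2$ we obtain
$$\langle TV,V\rangle=\tfrac12\operatorname{Re}(\bar\rho w_1^2+\rho w_2^2),\qquad\rho=p^2+\bar q^2,\qquad|\rho|^2=1-4c^2.\tag{7}$$

By (6) and (7), $T$ commutes with $\jmath$, anticommutes with $i$, and has trace zero.

Regard a section $V$ of $TM|_\Sigma$ as an $\mathbb R^n$-valued function. Then $\partial_{e_k}V=\nabla_{e_k}V+\sigma(e_k,V)$. Differentiating again, and using $\nabla\sigma=0$ and minimality, we get
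$$(\Delta-\kappa)V=\mathcal LV-2\sum_k\sigma(e_k,\nabla_{e_k}V),\qquad\mathcal L=\nabla^*\nabla-\tfrac\kappa2+T.\tag{8}$$
The first term on the right is tangent to $M$ and the second is normal. The operator $\mathcal L$ is symmetric and commutes with $\jmath$.

### 4.3 The test function

The Killing field $ia^\top$ is a linear function of $y$. It equals $i[a,y]$ on $\mathbb{CP}^2$ and $(y_1\times a_1,y_2\times a_2)$ on $S^2\times S^2$. So it is annihilated by $\Delta-\kappa$, and (8) gives $\mathcal L(ia^\top)=0$. Since $T$ anticommutes with $i$, this is equivalent to $\mathcal La^\top=2Ta^\top$.

For $a,b\in\mathbb R^n$ put
$$Z=ia^\top+b^\top,\qquad V=\jmath Z .$$
Then $\mathcal LV=2\jmath Tb^\top$, and
$$\|dV\|^2-\kappa\|V\|^2=(\mathcal LV,V)=(\mathcal LZ,Z)=2(Tb^\top,b^\top)=:Q(b).$$
The quadratic form $Q$ on $\mathbb R^n$ has trace $2\int_\Sigma\operatorname{tr}T=0$. So there is $b_0\ne0$ with $Q(b_0)\le0$.

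The linear map
$$\mathbb R^n\oplus\mathbb Rb_0\longrightarrow\mathbb R^n,\qquad(a,b)\longmapsto\int_\Sigma V,$$
has a nonzero element $(a,b)$ in its kernel. For this choice, $V$ has mean zero and $\|dV\|^2\le\kappa\|V\|^2$. Since $\lambda_1\ge\kappa$, we conclude that $(\Delta-\kappa)V=0$. By (8),
$$Tb^\top=0,\qquad\sum_k\sigma(e_k,\jmath\nabla_{e_k}Z)=0.\tag{9}$$

### 4.4 The case of $\mathbb{CP}^2$

By (6), $T$ is invertible. So (9) and (5) give $b=0$, and therefore $a\ne0$.

The matrix of $\nabla Z=iH_a$ in the frame $e_1,e_2$ is anti-Hermitian. Write it as
$$A=\omega\varepsilon+iS,\qquad\varepsilon=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
with $\omega$ real and $S$ real symmetric. The vectors $\jmath\nabla_{e_k}Z$ are the columns of $\varepsilon\bar A$. The block on $z^\perp$ of the second equation in (9) is therefore
$$0=\varepsilon\bar A+(\varepsilon\bar A)^*=-2\omega\,\mathrm{Id}-i(\operatorname{tr}S)\,\varepsilon .$$
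Hence $\omega=0$ and $\operatorname{tr}S=0$.

Since $\operatorname{tr}S=-6\langle a,y\rangle$, the function $\langle a,y\rangle$ vanishes on $\Sigma$. Its gradient $a^\top$ is then normal to $\Sigma$, so $Z=ia^\top$ is tangent to $\Sigma$. The intrinsic covariant derivative of $Z$ is $\operatorname{Re}A=\omega\varepsilon=0$, and $Z\neq0$ by (5). Thus $\Sigma$ is a flat torus.

It is classical that a flat minimal Lagrangian torus covers the Clifford torus [LOY]. To recall why, the Codazzi equation makes the cubic form the real part of a holomorphic cubic differential, which is constant in a parallel frame. The Gauss equation fixes its norm, and a rotation of the frame fixes its phase. The structure equations are then those of the Clifford torus.

It remains to show that the covering is trivial. The eigenvalues of the Clifford torus are the squared lengths of the vectors in a hexagonal frequency lattice, whose shortest nonzero vectors have squared length $6$. A nontrivial cover has a frequency outside this lattice. Subtracting the nearest lattice vector gives a nonzero frequency of squared length at most $2$, contrary to $\lambda_1\ge6$. This proves part 1.

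### 4.5 The case of $S^2\times S^2$

We use two facts from [CU, Propositions 1 and 2]. A Lagrangian surface with $c^2\equiv\frac14$ is congruent to an open subset of the antidiagonal. A Lagrangian surface with $c\equiv0$ is locally a product of two curves.

If $c^2\equiv\frac14$, then $\Sigma$ covers the antidiagonal, and the covering is trivial because the sphere is simply connected.

Otherwise, $T$ is invertible on a nonempty open set by (7). So (9) and (5) give $b=0$ and $a\ne0$. Put $h_k=\langle a_k,y_k\rangle$. In the frame $u_1,u_2$ we have $\nabla Z=-i\operatorname{diag}(h_1,h_2)$. Hence
$$\jmath\nabla_{e_1}Z=-ih_2\bar q\,u_1+ih_1\bar p\,u_2,\qquad\jmath\nabla_{e_2}Z=-ih_2p\,u_1-ih_1q\,u_2 .$$
The second equation in (9) becomes
$$(2c\,h_2\,y_1,\ -2c\,h_1\,y_2)=0 .$$

Suppose that $c\ne0$ on some nonempty open set. Both projections are local diffeomorphisms there, so each linear function $\langle a_k,\cdot\rangle$ vanishes on an open subset of $S^2$. This forces $a=0$, a contradiction.

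Hence $c\equiv0$, and $\Sigma$ is locally a product of curves. By minimality the curves are great circles, so $\Sigma$ covers a product of equators. The frequency lattice of that torus is $\mathbb Z^2$. As in §4.4, a nontrivial cover would have $\lambda_1\le\frac12<\kappa$. The covering is therefore trivial, which proves part 2. ∎
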